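\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\SH}{\mathit{SH}}
\newcommand{\Sh}{\mathit{Sh}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{property}[theorem]{Property}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Prescribing where symplectic cohomology vanishes]{Prescribing the characteristics\\ in which symplectic cohomology vanishes}
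\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Background}
Whether symplectic cohomology vanishes can depend on the characteristic of the coefficient field. This paper asks which patterns of vanishing occur. We work with Weinstein domains, or equivalently with Weinstein manifolds of finite type; smooth complex affine varieties are the standard examples (terminology is fixed in Section \ref{subsec:weinstein}). Writing $\bF_0 = \bQ$, set
\begin{equation}
\cV(X) = \{ p \;:\; \SH^*(X;\bF_p) = 0 \} \subset \{0,2,3,5,7,\dots\}.
\end{equation}
Field extensions have no effect on vanishing, so this accounts for all fields.

Abouzaid-Seidel \cite[Theorem 1.3]{as} considered an affine variety $X$ of real dimension $\geq 12$ and an integer $q \geq 1$. They changed the symplectic structure, within its almost symplectomorphism class, so as to add precisely the prime divisors of $q$ to $\cV(X)$. The strongest form of this result known to us is that of Lazarev-Sylvan \cite[Theorem 1.1]{ls}. It applies to all Weinstein domains of dimension $\geq 10$, and produces a subdomain whose wrapped Fukaya category is obtained from the original one by inverting $q$. A version which is functorial after stabilization appears in \cite{lst}.

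These results have two limitations. First, they all use a Lagrangian $n$-disc made from an embedding of a Moore space into $S^{n-1}$, and that requires $n \geq 5$. The lower dimensions are left as an open question in \cite[Section 1.1]{ls}. Second, only finitely many primes are affected. Infinite sets of primes appear in \cite[Theorem 1.6]{as} and \cite[Remark 1.3]{ls}, but there one has to give up finite type. We address both points.

\subsection{Finite sets of primes}
Let $\cW(X)$ be the category of twisted complexes over the wrapped Fukaya category. Over $\bZ$, we write $\cW(X;\bZ)[1/q]$ for its quotient by the cones of $q \cdot \id_L$, for all objects $L$.

\begin{theorem} \label{th:1}
Let $X$ be a Weinstein domain of dimension $2n \geq 6$, and $q \geq 1$ an integer. There is a Weinstein subdomain $\tilde{X} \subset X$ with smoothly trivial complement (in particular, almost symplectomorphic to $X$), such that Viterbo restriction induces an equivalence
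\begin{equation}
\cW(X;\bZ)[1/q] \simeq \cW(\tilde{X};\bZ).
\end{equation}
For a field $\bK$, the group $\SH^*(\tilde{X};\bK)$ is zero if the characteristic of $\bK$ divides $q$, and is isomorphic to $\SH^*(X;\bK)$ otherwise.
\end{theorem}

The new cases are dimensions $6$ and $8$. The proof replaces subsets of $S^{n-1}$ by a different source of torsion: there are two smooth balls $A,B \subset \bR^3$ such that the space of pairs $(a,b) \in A \times B$ with $|a-b| \leq 1$ has the homology of a Moore space.

\begin{remark}
The bound on the dimension is optimal. A Weinstein domain diffeomorphic to the unit cotangent bundle of $S^2$ is a filling of the unique tight contact structure on $\bR P^3$ \cite{honda}, hence is deformation equivalent to the standard one \cite{hind}. Its symplectic cohomology is therefore nonzero over every field.
\end{remark}

Lazarev-Sylvan also proved that in a simply-connected cotangent bundle, subdomains can do nothing other than invert integers \cite[Theorem 1.6]{ls}. Combining that with Theorem \ref{th:1} answers their question for $n = 3,4$:

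\begin{corollary} \label{th:1.5}
Let $M$ be a closed simply-connected {\em Spin} manifold of dimension $n \geq 3$. The wrapped Fukaya categories of Weinstein subdomains of $T^*M$ are exactly the zero category and the categories $\cW(T^*M;\bZ)[1/q]$, $q \geq 1$.
\end{corollary}

\subsection{Infinite sets of primes}
Our second result determines all possible sets $\cV(X)$, in any given almost symplectomorphism class. Recall that a set of integers is recursively enumerable if some algorithm lists its elements.

\begin{theorem} \label{th:2}
Let $X$ be a Weinstein domain of dimension $2n \geq 8$. For a subset $P \subset \{0,2,3,5,7,\dots\}$, the following are equivalent.
\begin{itemize}
\item[(i)] $P = \cV(\tilde{X})$ for some Weinstein domain $\tilde{X}$ almost symplectomorphic to $X$.
\item[(ii)] Either $0 \notin P$ and $P$ is recursively enumerable; or $0 \in P$ and $P$ contains all but finitely many primes.
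\end{itemize}
The implication from {\rm (i)} to {\rm (ii)} holds in every dimension.
\end{theorem}

The sets in (ii) are closed under finite unions. Hence one can add any recursively enumerable set of primes to $\cV(X)$, and not just the divisors of an integer. Taking $X$ to be a ball gives the following.

\begin{corollary} \label{th:2.5}
For $n \geq 4$, each of the following properties holds for some finite type Weinstein structure on $\bR^{2n}$.
\begin{itemize}
\item Symplectic cohomology is nonzero over $\bQ$, but vanishes over every field of positive characteristic.
\item Symplectic cohomology is nonzero in one prescribed characteristic, and in no other.
\item No algorithm can decide, given a prime $p$, whether symplectic cohomology over $\bF_p$ vanishes.
\end{itemize}
\end{corollary}

One would like to have Theorem \ref{th:2} in dimension $6$ as well, and we have not achieved that. In that dimension, every finite set of primes occurs: apply Theorem \ref{th:1} to the boundary connect sum of $X$ and the nonstandard ball from \cite[Section 4.2]{as}. However, our construction for infinite sets needs an $n$-manifold with an arbitrary finitely presented fundamental group. Note also that Theorem \ref{th:2} only controls vanishing; it does not identify $\cW(\tilde{X})$ with a localization of $\cW(X)$.

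\subsection{Attributions}
The use of Moore spaces goes back to \cite{as}. The passage from a Lagrangian disc to a subdomain in Section \ref{subsec:handles} is the argument of \cite{ls}; our contribution to Theorem \ref{th:1} is the disc. Torsion in linearized Legendrian contact homology has been found in other situations \cite{ees,golovko,lipshitz-ng}. Unsolvable problems from group theory were brought into the study of Liouville manifolds by Seidel \cite{seidel}, and developed by McLean \cite{mclean-comp}. Representations on a vector space $V \cong V \oplus V$ were used to prove nonvanishing by Sivek \cite{sivek}, and by Ekholm-Ng \cite{ekholm-ng} for a nonstandard $\bR^8$. Turning a domain into a ball by handle attachments which preserve symplectic cohomology follows \cite{mclean09,as}. Encoding ring relations through elementary matrices is a classical device.

\section{Notions and tools}

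\subsection{Weinstein domains and gluing\label{subsec:weinstein}}
Our reference is \cite{ce}. We do not distinguish between Weinstein homotopic structures, and a {\em subdomain} is a regular sublevel set of the Weinstein Morse function after such a homotopy. A {\em cocore} always means the Lagrangian cocore disc of a handle of index $n$, in a domain of dimension $2n$. Two domains are {\em almost symplectomorphic} if a diffeomorphism identifies their symplectic forms up to homotopy through nondegenerate two-forms.

A Morse function on a closed manifold $M$ makes $T^*M$ into a Weinstein domain, whose cocores are the fibres over the local maxima. Any finite set of points can be made into local maxima. Removing the corresponding handles leaves a subdomain which is homotopy equivalent to the complement of those points in $M$.

A {\em pair} $(Q,\Lambda)$ is a Weinstein domain with a closed Legendrian submanifold in its boundary. Two pairs with the same $\Lambda$ can be {\em glued} by attaching a Morse-Bott handle with core $\Lambda \times [-1,1]$. The result is a Weinstein domain, which up to homotopy depends only on the deformation classes of the pairs; see \cite[Section 3.1]{as} and \cite{eliashberg}. Gluing in the ball with its standard Legendrian unknot is the same as attaching a handle of index $n$.

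Suppose that some of the cocores of $Q$ are disjoint from $\Lambda$. Then their handles can be attached last, and $\Lambda$ flows down to the boundary of the remaining subdomain $Q' \subset Q$, away from the attaching spheres. Hence, gluing in $Q'$ instead of $Q$ produces a subdomain of the glued domain. Its complement consists of the same handles, with the same cocores.

\subsection{Wrapped Fukaya categories}
We write $\cW(Q,\Lambda)$ for the category of twisted complexes over the partially wrapped Fukaya category with stop $\Lambda$. Coefficients are in $\bZ$ or a field, and objects are oriented and {\em Spin}, so that the categories are $\bZ/2$-graded. For cotangent bundles we also use the standard $\bZ$-grading. Collapsing the grading does not affect whether a morphism group, in such a category or a quotient of it, is zero. Each component of a stop has a {\em linking disc}, which is an object of $\cW(Q,\Lambda)$. We need the following known facts.

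\begin{property}[{\cite[Theorems 1.1 and 1.4]{cdgg}, \cite{gps2}, \cite{ganatra}}] \label{th:generate}
For a Weinstein domain $X$, the cocores generate $\cW(X)$. Over a field, $\SH^*(X)$ is isomorphic to the Hochschild homology of $\cW(X)$, and it vanishes if and only if $\cW(X) = 0$.
\end{property}

\begin{property}[{\cite[Theorem 1.20 and Proposition 11.2]{gps2}}] \label{th:quotient}
Removing a stop, which may be a Legendrian or the core of a Weinstein hypersurface, has the effect of taking the quotient by its linking discs. If $X' \subset X$ is a subdomain, Viterbo restriction $\cW(X) \rightarrow \cW(X')$ is the quotient by the cocores of the handles in $X \setminus X'$.
\end{property}

\begin{property}[{\cite[Theorem 1.28]{gps2}}] \label{th:glue}
If $X$ is obtained by gluing $(Q_1,\Lambda)$ and $(Q_2,\Lambda)$, then $\cW(X)$ is the pretriangulated closure of the homotopy pushout of
\begin{equation}
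\cW(Q_1,\Lambda) \longleftarrow \cW(T^*\Lambda) \longrightarrow \cW(Q_2,\Lambda).
\end{equation}
\end{property}

The pair consisting of the ball and the standard unknot corresponds to the sector $T^*D^n$. Its category is generated by the linking disc $T$, which is a cotangent fibre and has endomorphism ring $\bZ$. When one uses this pair to attach a handle, $T$ is mapped to the cocore.

\subsection{Sheaves}
For a closed Legendrian $\Lambda \subset S^*M$, let $\Sh_\Lambda(M)$ be the unbounded derived category of sheaves on $M$ whose microsupport at infinity lies in $\Lambda$. It is compactly generated. We will only need the cases where $M$ is closed, oriented and {\em Spin}, or $M = \bR^n$. In those cases, the sign conventions of \cite{gps3} agree with ours.

\begin{property}[{\cite[Theorem 1.1]{gps3}}] \label{th:sheaf}
Suppose that $M$ and $\Lambda$ are real analytic. Then the idempotent completion of $\cW(T^*M,\Lambda)^{\mathit{op}}$ is equivalent to the category of compact objects in $\Sh_\Lambda(M)$. The fibre over a point outside the front of $\Lambda$ corepresents the stalk at that point, and a linking disc corepresents a microstalk.
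\end{property}

\begin{property}[{\cite[Theorem 3.7, Examples 3.10 and 3.11]{gks}}] \label{th:gks}
The time one map $\phi$ of a contact isotopy of $S^*M$ is quantized by an invertible kernel. This gives equivalences $\Sh_\Lambda(M) \simeq \Sh_{\phi(\Lambda)}(M)$, which preserve microstalks up to shift \cite[Section 7.5]{ks}. Take the geodesic flow, in the appropriate direction, for a time $r$ less than the injectivity radius. Then the kernel is the constant sheaf on $\{\mathrm{dist} \leq r\} \subset M \times M$.
\end{property}

From now on, a {\em ball} in a manifold is a smoothly embedded closed ball of codimension zero, and $\Gamma$ denotes derived sections.

\begin{lemma} \label{th:balls}
Let $M$ be closed and connected, and let $Z_1,\dots,Z_s \subset M$ be disjoint balls such that the conormal bundles of the $\partial Z_j$ are disjoint from $\Lambda$. There are points $z_j \in M$, a contactomorphism $\phi$ isotopic to the identity, and an equivalence $\Phi: \Sh_\Lambda(M) \rightarrow \Sh_{\Lambda'}(M)$, where $\Lambda' = \phi(\Lambda)$ is real analytic, such that:
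\begin{itemize}
\item $\phi^{-1}(S^*_{z_j}M)$ is one of the two conormals of $\partial Z_j$, so the front of $\Lambda'$ avoids $z_j$;
\item $(\Phi\cF)_{z_j} \simeq \Gamma(Z_j,\cF)$ for all $\cF$, and $\Phi$ preserves microstalks up to shift.
\end{itemize}
\end{lemma}

\begin{proof}
By the disc theorem, there is a metric in which the $Z_j$ are geodesic balls of a common radius $r$ less than the injectivity radius. Let $z_j$ be their centres, and apply Property \ref{th:gks} to the time $r$ geodesic flow. Afterwards, make the Legendrian analytic by a small isotopy \cite[Corollary 6.25]{ce}. That isotopy can be supported away from the fibres over neighbourhoods of the $z_j$, and then it does not change the stalks there.
\end{proof}

In this situation, let $Q \subset T^*M$ be the subdomain obtained by removing the handles with cocores $T^*_{z_j}M$. Let $Y$ be the result of gluing two copies of $(Q,\Lambda')$.

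\begin{lemma} \label{th:double}
Suppose that $M$ is oriented and {\em Spin}, and let $\bK$ be a field. Then $\SH^*(Y;\bK) \neq 0$ if and only if there is a nonzero $\cF \in \Sh_\Lambda(M;\bK)$ with $\Gamma(Z_j,\cF) = 0$ for all $j$.
\end{lemma}

\begin{proof}
Write $\cC = \cW(T^*M,\Lambda')$, and let $\cD$ be its quotient by the fibres $T^*_{z_j}M$. Let $Y_1$ be the result of gluing two copies of $(T^*M,\Lambda')$. The symmetry which exchanges the two halves of $Y_1$ acts on the gluing region $T^*\Lambda' \times T^*[-1,1]$ as the identity times rotation by $\pi$, and that rotation reverses the orientation of the middle fibre. Hence the two functors $\cW(T^*\Lambda') \rightarrow \cC$ in Property \ref{th:glue} agree up to a shift. We therefore get a functor $\cW(Y_1) \rightarrow \cC$ which is the identity on one copy of $\cC$, and a shift on the other.

By Property \ref{th:quotient}, $\cW(Y)$ is the quotient of $\cW(Y_1)$ by the two copies of the fibres. So we have induced functors
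\begin{equation}
\cD \rightrightarrows \cW(Y) \longrightarrow \cD.
\end{equation}
The images of the first two generate, and both compositions are equivalences. Thus $\cW(Y) = 0$ if and only if $\cD = 0$. By Property \ref{th:sheaf}, the latter means that the objects corepresenting the stalks at the $z_j$ split-generate the compact objects of $\Sh_{\Lambda'}(M)$. In a compactly generated category, this is equivalent to the vanishing of their right orthogonal \cite{neeman}. Now apply Lemma \ref{th:balls} and Property \ref{th:generate}.
\end{proof}

\subsection{Flexible cobordisms}
A Weinstein cobordism is flexible if its index $n$ handles are attached along loose Legendrian links.

\begin{property} \label{th:flex}
In dimensions $2n \geq 6$, the following hold.
\begin{itemize}
\item[(i)] Attach smooth handles of index $\leq n$ to a Weinstein domain, which may be empty. If the almost symplectic structure extends over the handles, then in the same homotopy class there is an extension by a flexible Weinstein cobordism \cite[Theorem 13.1]{ce}.
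\item[(ii)] If $X \setminus X'$ is flexible, Viterbo restriction $\cW(X) \rightarrow \cW(X')$ is an equivalence. This follows from Property \ref{th:quotient}, because the cocores of handles attached along a loose link are zero objects \cite[Section 2]{ls}.
\item[(iii)] Every connected Weinstein cobordism is homotopic, relative to its negative boundary, to a flexible cobordism followed by a smoothly trivial one \cite[Theorem 1.5 and Section 3]{lazarev}.
\end{itemize}
\end{property}

\section{Inverting an integer}

Throughout this section, fix $n \geq 3$ and $q \geq 1$.

\subsection{Two graphs}
Graphs may have multiple edges. For a graph $E$, let $L(E)$ be the lattice of integral $0$-chains whose coefficients sum to zero.

\begin{lemma} \label{th:graphs}
There are connected planar graphs $E$ and $E'$, with oriented edges $e_1,\dots,e_N$ and $e'_1,\dots,e'_N$ respectively, such that the map
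\begin{equation} \label{eq:matrix}
\bZ^N \longrightarrow L(E) \otimes L(E')
\end{equation}
which sends the $i$-th basis vector to $\partial e_i \otimes \partial e'_i$ is injective, with cokernel $\bZ/q$.
\end{lemma}

\begin{proof}
The vertex sets will be $\{0,1,2,3\}$ and $\{0,1,\dots,2q\}$. Write $\epsilon_k = [k] - [0] \in L(E)$ and $\eta_j = [j] - [0] \in L(E')$, so that $\eta_0 = 0$. Consider the following $N = 6q$ elements, where $1 \leq j \leq 2q$:
\begin{equation} \label{eq:list}
\begin{aligned}
& \epsilon_1 \otimes (\eta_j - \eta_{j-1}) && \text{for $j \geq 2$;} \\
& \epsilon_2 \otimes \eta_j, \quad \epsilon_3 \otimes (\eta_j - \eta_{j-1}) && \text{for $j$ odd;} \\
& (\epsilon_2 - \epsilon_1) \otimes \eta_j, \quad (\epsilon_3 - \epsilon_2) \otimes (\eta_j - \eta_{j-1}) && \text{for $j$ even;} \\
& \epsilon_3 \otimes \eta_{2q}.
\end{aligned}
\end{equation}
Every factor is a difference of two vertices, so each element of the list specifies one edge of $E$ and one of $E'$. Both graphs are connected. $E$ is planar since it has four vertices. $E'$ is planar since, up to multiple edges, it is a subgraph of the cone over a path.

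Let $y_{k,j}$ be the class of $\epsilon_k \otimes \eta_j$ in the quotient by the first three lines of \eqref{eq:list}. Those relations express every $y_{k,j}$, successively and uniquely, in terms of $y = y_{1,1}$. Namely, $y_{1,j} = y$ for all $j$. Next, $y_{2,j}$ is $0$ for odd $j$ and $y$ for even $j$. Finally, $y_{3,j} - y_{3,j-1}$ is $0$ for odd $j$ and $y$ for even $j$, where $y_{3,0} = 0$. So that quotient is freely generated by $y$, and the last element of the list becomes $qy$. Both sides of \eqref{eq:matrix} have rank $6q$ and the cokernel is finite, so the map is injective.
\end{proof}

\subsection{Two balls}
Choose points $p_1,\dots,p_N \in \bR^{n-1}$ at pairwise distances greater than $1$. Embed $E$ in the plane and fill in its bounded faces, obtaining a contractible complex with cellular chain complex $C$. Thickening the cells gives a handle decomposition of a two-disc. Correspondingly, there is a proper Morse function on $\bR^2$ with Morse complex $C$, whose critical points of index $0$, $1$ and $2$ have values $-2$, $0$ and $1$. Add a positive definite quadratic form in $n-3$ further variables. Then compose with a diffeomorphism of $\bR^{n-1}$, so that the critical point corresponding to $e_i$ becomes $p_i$; this is possible because $n - 1 \geq 2$. We get a proper Morse function
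\begin{equation}
g: \bR^{n-1} \longrightarrow [-2,\infty),
\end{equation}
whose sublevel sets $\{g \leq c\}$, for $c > 1$, are balls. Define $C'$ and $g'$ in the same way from $E'$, using the same points $p_i$. For large $R$, set
\begin{equation}
\begin{aligned}
f_R(x,y) & = g(x) + g'(y) + R - \sqrt{R^2 + 1 - |x-y|^2} \\
& = g(x) + g'(y) + \frac{|x-y|^2 - 1}{2R} + O(R^{-3}).
\end{aligned}
\end{equation}
Since $f_R \leq 0$ implies $g(x) + g'(y) \leq 1/(2R)$, we only need to consider this function on a fixed compact subset, where the expansion holds in the $C^\infty$ sense.

\begin{lemma} \label{th:morse}
For large $R$, zero is a regular value of $f_R$. The reduced integral homology of $\{f_R \leq 0\}$ is $\bZ/q$ in degree one, and zero in all other degrees.
\end{lemma}

\begin{proof}
The function $g(x) + g'(y)$ has Morse complex $C \otimes C'$. Its critical points with negative value are those for which at least one factor is a vertex; they span a subcomplex $C^-$. Its critical points with value zero are the $(p_i,p_j)$, corresponding to $e_i \otimes e'_j$. Passing to the small perturbation $f_R$ does not change the Morse complex, or the sign of any nonzero critical value. The critical point near $(p_i,p_j)$ acquires the value
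\begin{equation}
\frac{|p_i-p_j|^2 - 1}{2R} + O(R^{-2}),
\end{equation}
which is negative for $i = j$ and positive otherwise. Hence, the homology of $\{f_R \leq 0\}$ is that of the subcomplex spanned by $C^-$ and the elements $e_i \otimes e'_i$.

We have $(C \otimes C')/C^- = (C/C_0) \otimes (C'/C'_0)$. The homology of $C/C_0$ is $L(E)$, placed in degree one, and an edge $e$ represents $\partial e$. The same holds for $C'$. Since $C \otimes C'$ has the homology of a point, the reduced homology of $C^-$ is $L(E) \otimes L(E')$, placed in degree one, and the boundary of $e_i \otimes e'_i$ represents $\partial e_i \otimes \partial e'_i$. So the reduced homology of our sublevel set consists of the cokernel of \eqref{eq:matrix} in degree one, and its kernel in degree two.
\end{proof}

\begin{lemma} \label{th:two-balls}
There are balls $A,B \subset \bR^n$ and a number $\rho > 0$ with the following properties.
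\begin{itemize}
\item $A$ lies in the interior of a round ball $O$, which is disjoint from $B$ and has diameter less than $\rho$.
\item $\rho$ is a regular value of the distance function on $\partial A \times \partial B$.
\item The space $S = \{(a,b) \in A \times B \,:\, |a-b| \leq \rho\}$ has reduced homology $\bZ/q$, concentrated in degree one.
\end{itemize}
\end{lemma}

\begin{proof}
Take a smooth concave function $\chi: \bR \rightarrow \bR$ with a nondegenerate maximum, such that $\chi(s) = s$ for $s \leq 4$. In $\bR^{n-1} \times \bR$, set
\begin{equation}
A = \{(x,s) \,:\, g(x) \leq \chi(s)\}, \qquad
B = \{(y,-R-s') \,:\, g'(y) \leq \chi(s')\}.
\end{equation}
$A$ is a rounded version of $\{g \leq \max \chi\} \times [0,1]$, hence a ball, and similarly for $B$. Take $\rho^2 = R^2+1$. For large $R$ the first property holds, and the inequality $|a-b| \leq \rho$ becomes
\begin{equation} \label{eq:near}
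s + s' + R - \sqrt{R^2 + 1 - |x-y|^2} \leq 0.
\end{equation}
Since $s,s' \geq -2$, this forces $s,s' < 4$. Therefore, $S$ is described by \eqref{eq:near} together with $s \geq g(x)$ and $s' \geq g'(y)$. Decreasing $s$ and $s'$ gives a deformation retraction onto a copy of $\{f_R \leq 0\}$, so Lemma \ref{th:morse} yields the third property. Because zero is a regular value of $f_R$, this persists under small changes of $\rho$. By Sard's theorem, we can use such a change to achieve the second property.
\end{proof}

\subsection{A Lagrangian disc}

\begin{proposition} \label{th:disc}
There is a pair $(Q,\Lambda')$, deformation equivalent to the $2n$-dimensional ball with its standard unknot, and a cocore $D \subset Q$ disjoint from $\Lambda'$, such that
\begin{equation} \label{eq:cone}
D \cong \Cone(q \cdot \id_T) \quad \text{in $\cW(Q,\Lambda';\bZ)$,}
\end{equation}
up to shift. Here $T$ is the linking disc.
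\end{proposition}

\begin{proof}
We work on $S^n = \bR^n \cup \{\infty\}$. Let $\cG$ be the derived pushforward of the constant sheaf $\bZ$ under the projection
\begin{equation}
\{(a,b) \in A \times \bR^n \,:\, |a-b| \leq \rho\} \longrightarrow S^n, \qquad (a,b) \longmapsto b.
\end{equation}
By Property \ref{th:gks}, this is the image of $\bZ_A$ under the quantized Euclidean geodesic flow for time $\rho$. So its microsupport at infinity is an embedded Legendrian sphere $\Lambda$, and its microstalk is $\bZ$ up to shift. The front of $\Lambda$ consists of the points $a + \rho\,\nu(a)$, where $a \in \partial A$ and $\nu$ is the outward unit normal. Set
\begin{equation}
\cF = \Cone(\bZ_{S^n} \rightarrow \cG) \in \Sh_\Lambda(S^n).
\end{equation}
This has the same microstalk as $\cG$. The fibre of our projection over any $b \in O$ is all of $A$, so $\cF|O = 0$. By proper base change, $\Gamma(B,\cF)$ computes the reduced cohomology of $S$, which is $\bZ/q$ in degree two.

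The front of $\Lambda$ avoids $O$, since $\rho$ exceeds the diameter of $O$. A point of $\Lambda$ conormal to $\partial B$ would give a segment of length $\rho$ orthogonal to both $\partial A$ and $\partial B$, and there is none. Hence Lemma \ref{th:balls} applies with $Z_1 = O$ and $Z_2 = B$. We obtain $\Lambda'$ and $\cF' = \Phi\cF$, where
\begin{equation}
\cF'_{z_1} = 0, \qquad \cF'_{z_2} \simeq (\bZ/q)[-2].
\end{equation}
Let $Q \subset T^*S^n$ be the subdomain obtained by removing the handle with cocore $T^*_{z_1}S^n$, and let $D = T^*_{z_2}S^n$, which we take to be one of the remaining cocores. $Q$ is the convex completion of the cotangent bundle of $S^n \setminus \{z_1\} \cong \bR^n$. It is therefore a standard ball, and $\partial D$ is a standard unknot.

To see that $\Lambda'$ is also standard, shrink $A$ to a round ball by an isotopy inside $O$. This induces a Legendrian isotopy of $\Lambda$, whose fronts avoid $O$ for the same reason as before. It ends at a conormal of a round sphere enclosing $O$. From there we can continue, still over $S^n \setminus O$, to the cotangent sphere at $\infty$, and then to either conormal of $\partial B$. Applying $\phi$, we find that $\Lambda'$ is Legendrian isotopic to $\partial D$ in the complement of $S^*_{z_1}S^n$, and hence in $\partial Q$.

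It follows that $T$ generates $\cW(Q,\Lambda')$ and has endomorphism ring $\bZ$. Thus $D \cong K \otimes T$ for a finite complex $K$ of free abelian groups. By Property \ref{th:sheaf}, the restriction of $\cF'$ to $S^n \setminus \{z_1\}$ defines an exact functor from $\cW(T^*\bR^n,\Lambda')$ to complexes of abelian groups. That category is the one associated to $Q$ with two stops, namely $\Lambda'$ and the boundary of the zero-section. The linking disc of the second stop is a fibre near $z_1$, which our functor sends to zero. By Property \ref{th:quotient}, the functor descends to $\cW(Q,\Lambda')$. It takes $T$ to a shift of $\bZ$, and $D$ to a shift of $\bZ/q$. Hence $K$ is a shift of $\bZ \xrightarrow{q} \bZ$, up to homotopy equivalence.
\end{proof}

\subsection{Replacing the handles\label{subsec:handles}}

\begin{proof}[Proof of Theorem \ref{th:1}]
We may assume that $X$ is connected. Write it as a subcritical domain with $m$ handles of index $n$ attached, whose cocores are $T_1,\dots,T_m$. Equivalently, $X$ is obtained by gluing $m$ copies of the pair from Proposition \ref{th:disc} to the subcritical domain. In this second presentation, the copies $D_i$ of $D$ are cocores. Removing their handles leaves a subdomain $X' \subset X$.

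Pushing \eqref{eq:cone} forward to $\cW(X)$ shows that $D_i$ is a shift of $\Cone(q \cdot \id_{T_i})$. The $T_i$ generate, and $L \mapsto \Cone(q \cdot \id_L)$ is an exact functor. So the $D_i$ generate the same subcategory as the cones of $q \cdot \id_L$ for all $L$. By Property \ref{th:quotient},
\begin{equation}
\cW(X';\bZ) \simeq \cW(X;\bZ)[1/q].
\end{equation}
Now use Property \ref{th:flex}(iii) to split $X \setminus X'$ into a flexible cobordism followed by a smoothly trivial one. Let $\tilde{X}$ be the union of $X'$ and the flexible part. By Property \ref{th:flex}(ii), restriction from $\tilde{X}$ to $X'$ is an equivalence, which proves the first statement.

Over a field $\bK$, the category $\cW(\tilde{X})$ is likewise the quotient of $\cW(X)$ by the $D_i$. If the characteristic divides $q$, then $T_i$ is a direct summand of a shift of $D_i$, and the quotient is zero. Otherwise the $D_i$ are zero objects, and the quotient functor is an equivalence. Property \ref{th:generate} translates this into the statement about symplectic cohomology.
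\end{proof}

The isomorphism \eqref{eq:cone} was proved in the $\bZ$-graded category of a ball. Hence the argument works equally well for any choice of grading on $X$, such as the one used in \cite[Theorem 1.6]{ls}. Corollary \ref{th:1.5} follows, with the zero category realized by the subcritical subdomain.

\section{Arbitrary sets of characteristics}

\subsection{The obstruction}

\begin{proposition} \label{th:necessary}
For any Weinstein domain $X$, the set $\cV(X)$ is recursively enumerable. If it contains $0$, it contains all but finitely many primes.
\end{proposition}

\begin{proof}
By \cite[Theorem 1.10]{giroux-pardon}, we may assume that $X$ is the total space of a Lefschetz fibration with Weinstein fibre $F$. The category $\cW(X,F;\bZ)$ is generated by a basis of Lefschetz thimbles. These form an exceptional collection, whose morphism groups are Floer cohomology groups of vanishing cycles, hence finitely generated \cite[Corollary 1.17 and Section 8.6]{gps2}. A complex of free abelian groups with finitely generated cohomology is homotopy equivalent to one of finite rank. By homological perturbation, we can therefore represent the thimbles by a directed strictly unital $A_\infty$-category with morphism spaces free of finite rank. Because of directedness, its structure is given by finitely many integers.

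Let $\Delta$ be the direct sum of the thimbles. Let $L$ be the direct sum of the finitely many linking discs of the core of $F$, written as a twisted complex of thimbles; this again involves only finitely many integers. By Property \ref{th:quotient}, $\cW(X)$ is the quotient by $L$. The endomorphism complex of $\Delta$ in that quotient is \cite{lo}
\begin{equation}
\hom(\Delta,\Delta) \oplus \bigoplus_{r \geq 0} \hom(L,\Delta) \otimes \hom(L,L)[1]^{\otimes r} \otimes \hom(\Delta,L)[1],
\end{equation}
and its tensor product with $\bF_p$ gives the corresponding complex over $\bF_p$. Bounding $r$ exhibits this as an increasing union of subcomplexes of finite rank, whose differentials can be computed from our finite amount of data. By Property \ref{th:generate}, $p \in \cV(X)$ if and only if the identity of $\Delta$ is exact over $\bF_p$ in one of those subcomplexes. For given $p$ and $r$, that is a decidable problem of linear algebra. Running through all pairs $(p,r)$ enumerates $\cV(X)$.

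If the identity is exact over $\bQ$, a nonzero multiple of it is exact over $\bZ$. Every prime which does not divide that multiple lies in $\cV(X)$.
\end{proof}

\subsection{Rings and groups}
For the converse, fix a set $P$ as in Theorem \ref{th:2}(ii). Rings are unital and associative, but need not be commutative.

\begin{lemma} \label{th:ring}
There is a free group $F = \langle x_0,\dots,x_l \rangle$ and a recursively enumerable two-sided ideal $I \subset \bZ[F]$, such that the ring $\mathcal{S} = \bZ[F]/I$ has the following properties. The element $x_0 - 1$ is invertible; and for a field $\bK$, we have $\mathcal{S} \otimes \bK = 0$ if and only if $\mathrm{char}(\bK) \in P$.
\end{lemma}

\begin{proof}
We first find a recursively presented ring $\mathcal{R}$ with the second property. If $0 \in P$, take $\mathcal{R} = \bZ/m$, where $m$ is the product of the primes not in $P$. If $0 \notin P$, take
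\begin{equation}
\mathcal{R} = \bZ\langle \alpha,\beta,\gamma \rangle \big/ \big( p\, \beta \gamma^p \alpha - 1 \;:\; p \in P \big).
\end{equation}
Every $p \in P$ is invertible in this ring. Suppose on the other hand that $\mathrm{char}(\bK) \notin P$. Take a $\bK$-vector space $V$ of countably infinite dimension, with a decomposition $V = \bigoplus_{k \geq 0} V_k$ and isomorphisms $\alpha_k: V \rightarrow V_k$. Set $\alpha = \alpha_0$ and $\gamma|V_k = \alpha_{k+1}\alpha_k^{-1}$. Let $\beta|V_k$ be $k^{-1}\alpha_k^{-1}$ if $k \in P$, and zero otherwise. This makes $V$ into an $\mathcal{R} \otimes \bK$-module, so $\mathcal{R} \otimes \bK \neq 0$.

Now let $\mathcal{S}$ be the ring of $2 \times 2$ matrices over $\mathcal{R}$. It is generated by the units
\begin{equation}
x_0 = \begin{pmatrix} 1 & 1 \\ 1 & 0 \end{pmatrix}, \quad
\begin{pmatrix} 1 & 0 \\ 1 & 1 \end{pmatrix}, \quad
\begin{pmatrix} 1 & u \\ 0 & 1 \end{pmatrix},
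\end{equation}
where $u$ ranges over $1$ and the generators of $\mathcal{R}$. The matrix $x_0 - 1$ has determinant $-1$. An element of $\bZ[F]$ lies in $I$ exactly when four explicitly computable elements of $\mathcal{R}$ vanish, so $I$ is recursively enumerable.
\end{proof}

Let $G_2$ be the free group on generators $x_0,\dots,x_l,d_0,\dots,d_l,\sigma,t$. Write $d: F \rightarrow G_2$ for the homomorphism $x_i \mapsto d_i$, and set $e = d_0 t d_0^{-1} t^{-1}$. Let $G_0$ be the quotient of $G_2$ by the relations
\begin{equation} \label{eq:relations}
\sigma^2 = 1, \qquad
\prod_j \big( d(w_j)\, e\, d(w_j)^{-1} \big)^{n_j} = 1 \;\; \text{ for every } \sum_j n_j w_j \in I.
\end{equation}
This group is recursively presented. By Higman's theorem \cite{higman}, it embeds into a finitely presented group $G_1$. Write $\iota: G_2 \rightarrow G_0 \subset G_1$ for the composition, and set
\begin{equation}
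G = G_1 * G_2,
\end{equation}
which is finitely presented. Our letters will always denote elements of the factor $G_2$. Consider representations $V$ of $G$ over $\bK$, equipped with a linear map $a: V \rightarrow V$, such that
\begin{equation} \label{eq:closed}
d_i\, a = a\, x_i, \qquad \sigma d_i \sigma\, a = a, \qquad t\, a = a, \qquad \iota(h)\, a = a\, h
\end{equation}
for all $i$ and all generators $h$ of $G_2$, and such that
\begin{equation} \label{eq:open}
(a,\, \sigma a) \text{ and } (a,\, \sigma e \sigma a) \text{ are isomorphisms } V \oplus V \longrightarrow V.
\end{equation}

\begin{lemma} \label{th:algebra}
There is a nonzero $(V,a)$ satisfying \eqref{eq:closed} and \eqref{eq:open} if and only if $\mathrm{char}(\bK) \notin P$.
\end{lemma}

\begin{proof}
Take such a $(V,a)$. By \eqref{eq:open}, $a$ is injective. The last equation in \eqref{eq:closed} extends to all $h \in G_2$, so the kernel of $\iota$ acts trivially, which means that the relations \eqref{eq:relations} hold on $V$. Use $(a,\sigma a)$ to write endomorphisms of $V$ as $2 \times 2$ matrices of endomorphisms of $V$. Then $a$ is the inclusion of the first summand, and \eqref{eq:closed} says that
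\begin{equation} \label{eq:matrices}
\sigma = \begin{pmatrix} 0 & 1 \\ 1 & 0 \end{pmatrix}, \quad
d_i = \begin{pmatrix} x_i & 0 \\ 0 & 1 \end{pmatrix}, \quad
t = \begin{pmatrix} 1 & \tau \\ 0 & \lambda \end{pmatrix}
\end{equation}
for some $\tau$ and $\lambda$. Since $t^{-1}$ has the same form as $t$, the entry $\lambda$ is invertible. A direct computation gives
\begin{equation}
e = \begin{pmatrix} 1 & \xi \\ 0 & 1 \end{pmatrix}, \quad \text{where } \xi = (x_0 - 1)\tau\lambda^{-1}; \qquad
(a,\, \sigma e \sigma a) = \begin{pmatrix} 1 & 1 \\ 0 & \xi \end{pmatrix}.
\end{equation}
So $\xi$ is invertible, by \eqref{eq:open}. The product in \eqref{eq:relations} is the unipotent matrix with upper right entry $(\sum_j n_j w_j)\,\xi$. Hence $I$ acts by zero, and $V$ is a nonzero module over $\mathcal{S} \otimes \bK$. By Lemma \ref{th:ring}, $\mathrm{char}(\bK) \notin P$.

Conversely, suppose that $\mathcal{S} \otimes \bK \neq 0$. Let $V$ be a direct sum of countably infinitely many copies of that ring, with its action of the $x_i$. Choose a linear isomorphism $V \oplus V \cong V$, and let $a$ be the inclusion of the first summand. Define the other generators of $G_2$ by \eqref{eq:matrices}, with $\tau = \lambda = 1$. Then $\xi = x_0 - 1$ is invertible. By the same computations, \eqref{eq:relations}, \eqref{eq:open} and the first three equations in \eqref{eq:closed} hold. In particular, $V$ is a representation of $G_0$.

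It remains to define the action of $G_1$. Let $V'$ be the direct sum of the induced representation $\bK[G_1] \otimes_{\bK[G_0]} V$ and a trivial representation of countably infinite dimension. This contains $V$ as a $G_0$-subrepresentation. Both $V \subset V'$ and $aV \subset V$ have countably infinite codimension, so $a$ extends to a linear isomorphism $V' \rightarrow V$. Transporting the $G_1$-action along it yields the last equation in \eqref{eq:closed}.
\end{proof}

\subsection{Sheaves with one wall}
From now on, $n \geq 4$. The equations \eqref{eq:closed} form a finite list of the form
\begin{equation} \label{eq:wall}
g_i^+ a = a\, g_i^-, \qquad i = 1,\dots,r,
\end{equation}
with $g_i^{\pm} \in G$.

\begin{lemma} \label{th:manifold}
There is a closed stably parallelizable $n$-manifold $M$, and a connected co-oriented hypersurface $H \subset M$, with the following properties. $M \setminus H$ is connected, with fundamental group $G$. The group $\pi_1(H)$ is free on $r$ generators. Pushing those generators off to the two sides of $H$, and joining them to the base point along two fixed paths $\gamma_\pm$, gives the elements $g_i^\pm$.
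\end{lemma}

\begin{proof}
Let $U$ be the boundary connect sum of $r$ copies of $S^1 \times D^{n-1}$, and $H = \partial U$. As $n \geq 4$, the group $\pi_1(H) = \pi_1(U)$ is free. Take the double of $U$, and join its two halves by a connect sum tube away from $H$. Then form the connect sum, again away from $H$, with one copy of $S^1 \times S^{n-1}$ for each generator of $G$. The result is a connect sum of copies of $S^1 \times S^{n-1}$, hence stably parallelizable.

The complement of $H$ is connected, and its fundamental group is free on the two sets of pushoffs together with the additional generators. Map that group onto $G$ in the required way. Since $G$ is finitely presented, the kernel is normally generated by finitely many elements. We kill those by surgeries on loops disjoint from $H$, with framings chosen to preserve stable parallelizability \cite[Section 5]{kervaire-milnor}.
\end{proof}

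Let $\Lambda \subset S^*M$ be one of the two conormals of $H$. Objects of $\Sh_\Lambda(M)$ are locally constant along $H$ and on its complement. We choose the conormal for which the stalks along $H$ map isomorphically to the nearby stalks on the negative side. Given such an $\cF$, let $V$ be the total cohomology of its stalk at the base point, which is a representation of $G$. The map from the stalk on $H$ to the positive side, combined with parallel transport along $\gamma_\pm$, gives a linear map $a: V \rightarrow V$ satisfying \eqref{eq:wall}. Clearly, $\cF = 0$ if and only if $V = 0$. Conversely, any $(V,a)$ satisfying \eqref{eq:wall} comes from a sheaf in $\Sh_\Lambda(M)$, concentrated in degree zero.

For $g \in G$, consider the following arc. It starts just on the negative side of $H$ and crosses $H$. Then it follows $\gamma_+$ to the base point, goes around $g$, returns along $\gamma_+$, and crosses $H$ back to the negative side. Do this for $g = \sigma$ and for $g = \sigma e \sigma$. Perturb the two arcs to be embedded and disjoint, and thicken them to balls $Z_1,Z_2$, each meeting $H$ transversely in two discs. Then the conormal bundles of the $\partial Z_j$ are disjoint from $\Lambda$.

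The complex $\Gamma(Z_j,\cF)$ is the homotopy fibre product of the stalks on the two discs over the stalk between them. Its cohomology therefore fits into a long exact sequence with the map $(a,-ga): V \oplus V \rightarrow V$, for the relevant $g$. Hence
\begin{equation} \label{eq:translate}
\Gamma(Z_1,\cF) = \Gamma(Z_2,\cF) = 0 \quad \Longleftrightarrow \quad \text{$(V,a)$ satisfies \eqref{eq:open}.}
\end{equation}

\begin{proposition} \label{th:y}
There is a connected Weinstein domain $Y$ of dimension $2n$, such that $\cV(Y) = P$, $H^n(Y;\bZ) = 0$, and $TY$ is trivial as a complex vector bundle.
\end{proposition}

\begin{proof}
Let $Y$ be the domain which Lemma \ref{th:double} associates to $(M,\Lambda,Z_1,Z_2)$. By that lemma, \eqref{eq:translate} and Lemma \ref{th:algebra}, we have $\cV(Y) = P$.

Up to homotopy equivalence, $Y$ consists of two copies of $Q \simeq M \setminus \{z_1,z_2\}$ glued along $\Lambda'$. Note that $H^n(Q) = 0$. The map $\Lambda' \rightarrow Q \rightarrow M$ is homotopic to the inclusion of $H$. Since $M \setminus H$ is connected, there is a loop in $M$ which meets $H$ transversely in one point, and its Poincar\'e dual restricts to a generator of $H^{n-1}(H) \cong \bZ$. So the first map in the Mayer-Vietoris sequence
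\begin{equation}
H^{n-1}(Q)^{\oplus 2} \longrightarrow H^{n-1}(\Lambda') \longrightarrow H^n(Y) \longrightarrow H^n(Q)^{\oplus 2}
\end{equation}
is onto, and $H^n(Y) = 0$.

The bundle $TQ$ is a restriction of $TM \otimes \bC$, hence stably trivial. Along $\Lambda'$, the two copies of $TQ$ are identified by the automorphism $1 \oplus (-1)$ of $T(T^*\Lambda') \oplus \bC$, which is homotopic to the identity. Therefore $TY$ is the pullback of $TQ$ under the folding map, and is stably trivial as well. A stably trivial complex bundle of rank $n$ over an $n$-dimensional complex is trivial.
\end{proof}

\subsection{Nonstandard balls}

\begin{lemma} \label{th:ball}
Let $Y$ be a connected Weinstein domain of dimension $2n \geq 6$, with $H^n(Y;\bZ) = 0$ and trivial complex tangent bundle. One can attach a flexible cobordism to $Y$ so as to obtain a domain $\Sigma$ diffeomorphic to the ball.
\end{lemma}

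\begin{proof}
For $k = 1,\dots,n-1$ in turn, we kill $\pi_k$ by attaching finitely many smooth $(k+1)$-handles, extending the trivialization of the tangent bundle as we go. At each stage, our manifold is built from handles of index $\leq n$, so it is $(n-1)$-connected relative to its boundary. Generators of $\pi_k$ can therefore be represented by disjoint embedded spheres in the boundary. Their normal bundles are stably trivial and have rank $2n-1-k > k$, hence are trivial. Since $\pi_k \mathit{SO}(2n-1-k) \rightarrow \pi_k \mathit{SO}(2n)$ is onto, the framings can be chosen so that the trivialization extends over the handles.

Handles of index less than $n$ preserve the condition $H^n = 0$. Before the last step, we thus have an $(n-2)$-connected manifold for which $H_n = 0$ and $H_{n-1} = \pi_{n-1}$ is free. Attaching $n$-handles along a basis of that group makes it contractible. The result $\Sigma$ is $2$-connected relative to its boundary, so the boundary is simply-connected, and $\Sigma$ is a ball by the h-cobordism theorem. The trivialization extends the almost symplectic structure of $Y$ over $\Sigma$, and we conclude by Property \ref{th:flex}(i).
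\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
Proposition \ref{th:necessary} shows that (i) implies (ii). Given $P$ as in (ii), take $Y$ from Proposition \ref{th:y} and enlarge it to a ball $\Sigma$ by Lemma \ref{th:ball}. By Properties \ref{th:flex}(ii) and \ref{th:generate}, $\cV(\Sigma) = P$.

Let $X_{\mathit{flex}}$ be a flexible Weinstein domain almost symplectomorphic to $X$, as provided by Property \ref{th:flex}(i). Its symplectic cohomology vanishes over every field. Let $\tilde{X}$ be the boundary connect sum of $X_{\mathit{flex}}$ and $\Sigma$. A ball has only one almost symplectic structure up to diffeomorphism and homotopy, so $\tilde{X}$ is almost symplectomorphic to $X$. By \cite{cieliebak},
\begin{equation}
\SH^*(\tilde{X};\bK) \cong \SH^*(X_{\mathit{flex}};\bK) \oplus \SH^*(\Sigma;\bK) = \SH^*(\Sigma;\bK).
\end{equation}
Hence $\cV(\tilde{X}) = P$.
\end{proof}

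For the three parts of Corollary \ref{th:2.5}, take $P$ to be, respectively: the set of all primes; the complement of a single element of $\{0,2,3,5,\dots\}$; and a set of primes which is recursively enumerable but not decidable.

\begin{thebibliography}{99}

\bibitem{as}
M.~Abouzaid and P.~Seidel.
\newblock Altering symplectic manifolds by homologous recombination.
\newblock Preprint arXiv:1007.3281, 2010.

\bibitem{cdgg}
B.~Chantraine, G.~Dimitroglou Rizell, P.~Ghiggini, and R.~Golovko.
\newblock Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 57, 2024. arXiv:1712.09126.

\bibitem{cieliebak}
K.~Cieliebak.
\newblock Handle attaching in symplectic homology and the chord conjecture.
\newblock {\em J. Eur. Math. Soc.}, 4:115--142, 2002.

\bibitem{ce}
K.~Cieliebak and Ya.~Eliashberg.
\newblock {\em From Stein to Weinstein and back}.
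\newblock Amer. Math. Soc., 2012.

\bibitem{ees}
T.~Ekholm, J.~Etnyre, and M.~Sullivan.
\newblock Orientations in Legendrian contact homology and exact Lagrangian immersions.
\newblock {\em Internat. J. Math.}, 16:453--532, 2005.

\bibitem{ekholm-ng}
T.~Ekholm and L.~Ng.
\newblock Legendrian contact homology in the boundary of a subcritical Weinstein 4-manifold.
\newblock {\em J. Differential Geom.}, 101:67--157, 2015.

\bibitem{eliashberg}
Ya.~Eliashberg.
\newblock Weinstein manifolds revisited.
\newblock In {\em Modern geometry}, volume~99 of {\em Proc. Sympos. Pure Math.}, pages 59--82. Amer. Math. Soc., 2018.

\bibitem{ganatra}
S.~Ganatra.
\newblock Symplectic cohomology and duality for the wrapped Fukaya category.
\newblock Preprint arXiv:1304.7312, 2013.

\bibitem{gps3}
S.~Ganatra, J.~Pardon, and V.~Shende.
\newblock Microlocal Morse theory of wrapped Fukaya categories.
\newblock {\em Ann. of Math.}, 199:943--1042, 2024.

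\bibitem{gps2}
S.~Ganatra, J.~Pardon, and V.~Shende.
\newblock Sectorial descent for wrapped Fukaya categories.
\newblock {\em J. Amer. Math. Soc.}, 37:499--635, 2024.

\bibitem{giroux-pardon}
E.~Giroux and J.~Pardon.
\newblock Existence of Lefschetz fibrations on Stein and Weinstein domains.
\newblock {\em Geom. Topol.}, 21:963--997, 2017.

\bibitem{golovko}
R.~Golovko.
\newblock On torsion in linearized Legendrian contact homology.
\newblock arXiv:2210.09203, 2022.

\bibitem{gks}
S.~Guillermou, M.~Kashiwara, and P.~Schapira.
\newblock Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems.
\newblock {\em Duke Math. J.}, 161:201--245, 2012.

\bibitem{higman}
G.~Higman.
\newblock Subgroups of finitely presented groups.
\newblock {\em Proc. Roy. Soc. London Ser. A}, 262:455--475, 1961.

\bibitem{hind}
R.~Hind.
\newblock Holomorphic filling of $\bR P^3$.
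\newblock {\em Commun. Contemp. Math.}, 2:349--363, 2000.

\bibitem{honda}
K.~Honda.
\newblock On the classification of tight contact structures I.
\newblock {\em Geom. Topol.}, 4:309--368, 2000.

\bibitem{ks}
M.~Kashiwara and P.~Schapira.
\newblock {\em Sheaves on manifolds}.
\newblock Springer, 1990.

\bibitem{kervaire-milnor}
M.~Kervaire and J.~Milnor.
\newblock Groups of homotopy spheres I.
\newblock {\em Ann. of Math.}, 77:504--537, 1963.

\bibitem{lazarev}
O.~Lazarev.
\newblock Simplifying Weinstein Morse functions.
\newblock {\em Geom. Topol.}, 24:2603--2646, 2020. arXiv:1808.03676.

\bibitem{ls}
O.~Lazarev and Z.~Sylvan.
\newblock Prime-localized Weinstein subdomains.
\newblock {\em Geom. Topol.}, 27:699--737, 2023. arXiv:2009.09490.

\bibitem{lst}
O.~Lazarev, Z.~Sylvan, and H.~L.~Tanaka.
\newblock Localization and flexibilization in symplectic geometry.
\newblock Preprint arXiv:2109.06069, 2021.

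\bibitem{lipshitz-ng}
R.~Lipshitz and L.~Ng.
\newblock Torsion in linearized contact homology for Legendrian knots.
\newblock arXiv:2308.13482, 2023.

\bibitem{lo}
V.~Lyubashenko and S.~Ovsienko.
\newblock A construction of quotient $A_\infty$-categories.
\newblock {\em Homology Homotopy Appl.}, 8:157--203, 2006.

\bibitem{mclean09}
M.~McLean.
\newblock Lefschetz fibrations and symplectic homology.
\newblock {\em Geom. Topol.}, 13:1877--1944, 2009.

\bibitem{mclean-comp}
M.~McLean.
\newblock Computability and the growth rate of symplectic homology.
\newblock Preprint arXiv:1109.4466, 2011.

\bibitem{neeman}
A.~Neeman.
\newblock The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 25:547--566, 1992.

\bibitem{seidel}
P.~Seidel.
\newblock A biased view of symplectic cohomology.
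\newblock In {\em Current Developments in Mathematics, 2006}, pages 211--253. Intl. Press, 2008.

\bibitem{sivek}
S.~Sivek.
\newblock The contact homology of Legendrian knots with maximal Thurston-Bennequin invariant.
\newblock {\em J. Symplectic Geom.}, 11:167--178, 2013.

\end{thebibliography}

\end{document}
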